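\documentclass[12pt]{amsart}
\usepackage{amsmath,latexsym,amssymb}

\newcommand{\rar}{\rightarrow}
\newcommand{\lar}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\Box$}
\def\n{\mathfrak{n}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\Rgr{R^{+\mathrm{gr}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The Ampleness of Tschirnhausen Bundles]
{The Ampleness of Tschirnhausen Bundles \\ on Homogeneous Spaces}
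\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification}.
Primary 14E20; Secondary 13A35, 13C14, 14J60, 14M17.}

\begin{abstract}
The subject of this paper is a conjecture of Debarre: If $f:X\rar Y$ is a
finite covering of a rational homogeneous space of Picard number one by a
smooth projective variety, then the vector bundle $(f_*\cO_X/\cO_Y)^{\vee}$
is ample. We prove it for all such spaces, in every characteristic that does
not divide the degree of $f$. For arbitrary Picard number we determine
exactly how far the bundle is from being ample. The main step embeds the
coordinate ring of a family of curves into a big Cohen-Macaulay algebra.
Theorems of Barth--Lefschetz type for coverings of small degree follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple group over an algebraically closed field
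$k$, let $P$ be a reduced parabolic subgroup, and let $Y=G/P$ have dimension
$n>0$. By a {\em covering} of $Y$ we mean a finite surjective morphism
$f:X\rar Y$ of degree $d\geq 2$, with $X$ smooth and irreducible. Such a map
is flat, and it is recorded by a sheaf of algebras and by a vector bundle of
rank $d-1$,
\[ \cA=f_*\cO_X, \qquad E=(\cA/\cO_Y)^{\vee}. \]
The latter is the {\em Tschirnhausen bundle} of $f$. Over the complex numbers
its positivity has been studied since Lazarsfeld \cite{La80} proved that $E$
is always ample when $Y=\PP^n$. The work closest to ours is in \cite{Kim},
\cite{Ma} and \cite{KM}. Other base varieties are treated in \cite{PS} and
\cite{De06}.

Our concern is with the following conjecture of Debarre (see \cite{KM}):

\medskip

If $Y$ is a complex rational homogeneous space of Picard number one, then the
Tschirnhausen bundle of every covering of $Y$ is ample.

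\medskip

It is known for Grassmannians (\cite{Kim}, \cite{Ma}). Kim and Manivel
\cite{KM} proved it for Lagrangian Grassmannians and for quadrics of dimension
at most six. They also showed that $E$ is generated by its global sections on
every complex $G/P$, and proposed an extension of the conjecture to higher
Picard number. To our knowledge the general case has remained open, already
for quadrics of large dimension. Three features of the question guide what
follows.

\medskip

(1) Ampleness restricts the topology of $X$. By \cite{La80} it implies that
\[ f^*: H^i(Y,\QQ)\lar H^i(X,\QQ) \]
is bijective for $i\leq n+1-d$. Coverings of small degree then resemble the
subvarieties of small codimension in Barth's theorem.

\medskip

(2) In higher Picard number there is a visible obstruction. If $Q\supseteq P$
is parabolic and the composite $X\rar Y\rar G/Q$ has a disconnected fiber,
then $E$ has a trivial quotient on a copy of $Q/P$. We set
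\[ r(f)=\max\{\dim Q/P \mid X\rar G/Q \mbox{ has a disconnected fiber}\}.\]
When $f$ is separable, $Q=P$ always occurs in this maximum, while $Q=G$ never
does. One would like to know whether there are other obstructions.

\medskip

(3) The conjecture is a statement about the sign of a Chern number. Once $E$
is globally generated, every nonzero subsheaf $M$ of the pullback of
$E^{\vee}$ to a curve satisfies $c_1(M)\leq 0$, and the point is to exclude
equality. Equality would produce a nonconstant global function on the preimage
of the curve. For a curve inside the branch locus this function may be
nilpotent, and connectedness theorems do not detect it.

\medskip

In our main result (Theorem~\ref{main}) we assume only that the characteristic
of $k$ does not divide $d$. We prove that $E$ is globally generated, and that
the largest dimension of a fiber of $\PP(E)\rar \PP(H^0(Y,E))$ is exactly
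$r(f)$. Debarre's conjecture is the case where $P$ is maximal
(Corollary~\ref{debarre}). The condition on the characteristic cannot be
dropped (Example~\ref{wild}), although global generation holds without it
(Proposition~\ref{spanned}). Over $\mathbb{C}$ we deduce a Barth--Lefschetz
theorem for coverings of any $G/P$ (Theorem~\ref{barth}).

We phrase the case of equality in (3) as an embedding argument, following
Ghezzi, Hong and
Vasconcelos \cite{GHV}. To decide when the Chern coefficient $e_1$ of a
parameter ideal can vanish, they embed the ring into a Cohen-Macaulay module,
a big one if necessary, and they factor out parameters until the dimension is
two. The defect is then a piece of first local cohomology, which the embedding
brings under control. We treat in a similar way the coordinate ring of the family
formed by the preimages of all translates of a curve. The parameters to be
factored out are local coordinates on $G$, the unwanted functions are the
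degree zero part of the first local cohomology of the quotient, and the
Cohen-Macaulay module is the algebra of Hochster and Huneke \cite{HH}. The
argument makes no distinction between the types of $G$.

\section{Preliminaries}

This section fixes notation and states the results from the literature on
which the proofs rest. We refer to \cite{Hu} for algebraic groups and to
\cite{La04} for ample vector bundles. Points of varieties are closed points.

\medskip

If $d$ is invertible in $k$, the trace gives a decomposition
$\cA=\cO_Y\oplus E^{\vee}$. Suppose that $E$ is globally generated and put
$V=H^0(Y,E)$, so that $E^{\vee}$ is a subbundle of $V^{\vee}\otimes \cO_Y$.
For $0\neq v\in V^{\vee}$ consider the closed set
\[ Z_v=\{y\in Y \mid v\in E^{\vee}\otimes k(y)\}. \]
The projection to $Y$ identifies the fibers of $\PP(E)\rar \PP(V)$ with the
sets $Z_v$. Thus $E$ is {\em $r$-ample} in the sense of Sommese \cite{So} when
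all $Z_v$ have dimension at most $r$, and it is ample when they are all
finite. The next observation underlies Gieseker's criterion for ampleness
(\cite{Gi}).

\begin{lemma}\label{fibers}
Suppose that $E$ is globally generated, and let $\gamma:Z\rar Y$ be a morphism
from an irreducible projective variety. Then
$H^0(Z,\gamma^*E^{\vee})\neq 0$ if and only if $\gamma(Z)\subseteq Z_v$ for
some $v\neq 0$.
\end{lemma}

\demo The global sections of $V^{\vee}\otimes\cO_Z$ are the constant vectors
$v\in V^{\vee}$. A nonzero one lies in the subbundle $\gamma^*E^{\vee}$
precisely when $\gamma(Z)\subseteq Z_v$. \QED

\bigskip

We write $P_y$ for the stabilizer of $y\in Y$. A parabolic subgroup
$Q\supseteq P_y$ defines a projection
\[ \pi_Q:Y\lar G/Q, \qquad gy\mapsto gQ, \]
whose fibers are the translates $gQy\simeq Q/P_y$. Up to an isomorphism of the
target, $\pi_Q$ is one of the projections in the definition of $r(f)$. For a
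nonempty subset $Z\subseteq Y$, let $Q_Z$ be the subgroup generated by all
$P_z$ with $z\in Z$.

\begin{lemma}\label{stabilizers}
Let $Z\subseteq Y$ be an irreducible closed subvariety of positive dimension.
Then $Q=Q_Z$ is parabolic, $Z$ lies in a fiber of $\pi_Q$, and $Z$ contains an
irreducible curve $C$ with $Q_C=Q$.
\end{lemma}

\demo The subgroups containing a given Borel subgroup are parabolic, finite in
number, pairwise nonconjugate, and equal to their normalizers
(\cite[Sections 23 and 29]{Hu}). In particular $Q$ is parabolic, and it is
generated by the stabilizers of finitely many points of $Z$. For $C$ we may
take any irreducible curve of $Z$ through these points.

If $z$ and $gz$ belong to $Z$, then both $Q$ and $g^{-1}Qg$ contain $P_z$.
Hence they are equal, and $g\in Q$. This gives $Z\subseteq Qz$. \QED

\bigskip

The preimage of a subvariety of $Y$ may be very singular. As in Kleiman's
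transversality theorem (\cite{Kl}), smoothness is recovered by taking all of
its translates at once.

\begin{lemma}\label{family}
Let $\gamma:C\rar Y$ be a morphism from a smooth irreducible variety, and let
\[ \cW_{\gamma}=(G\times C)\times_Y X, \]
where $G\times C\rar Y$ is given by $(g,c)\mapsto g\gamma(c)$. Then
$\cW_{\gamma}$ is smooth and irreducible, and it is finite and flat of degree
$d$ over $G\times C$.
\end{lemma}

\demo The last assertion holds by base change. The map $G\rar G/P$ is locally
trivial in the Zariski topology, so locally on $C$ we can write
$\gamma(c)=s(c)P$ with $s$ a morphism to $G$. Using the automorphism
$(g,c)\mapsto (gs(c),c)$, we see that
\[ G\times C\lar Y\times C, \qquad (g,c)\mapsto (g\gamma(c),c),\]
is locally trivial with fiber $P$. The same is then true of its base change
$\cW_{\gamma}\rar X\times C$. Since $P$ is smooth and connected, the lemma
follows. \QED

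\bigskip

Throughout, $(S,\n)$ denotes the local ring of $G$ at the identity, and $K$
its field of fractions. When $\gamma$ is the inclusion of a point $y$, we write
$\cW_y$ for $\cW_{\gamma}$ and set
\[ \cW_y\times_G \Spec S=\Spec D_y. \]
By Lemma~\ref{family}, $D_y$ is a regular domain, free of rank $d$ over $S$,
and $D_y/\n D_y=\cA\otimes k(y)$.

\medskip

We shall need three theorems in characteristic $p>0$. The first one provides
the Cohen-Macaulay module.

\begin{theorem}[{\cite[Theorem 5.15]{HH}}]\label{bigCM}
Let $R$ be an $\mathbb{N}$-graded domain of characteristic $p$, finitely
generated over an excellent local ring $R_0$. Then $R$ is a graded subring of
an $\mathbb{N}$-graded domain $\Rgr$, integral over $R$, on which every
homogeneous system of parameters of $R$ is a regular sequence.
\end{theorem}

\begin{theorem}[\cite{Ho}]\label{summand}
If $D$ is a regular domain of characteristic $p$ and $D\subseteq D'$ is an
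integral extension, then $ID'\cap D=I$ for every ideal $I$ of $D$.
\end{theorem}

For a power $q$ of $p$, an additive map $\varphi$ is {\em $q^{-1}$-linear} if
$\varphi(u^qw)=u\varphi(w)$. A $q^{-1}$-linear endomorphism of a ring, or of a
sheaf of rings, is a {\em splitting} if $\varphi(1)=1$. The flag variety has a
splitting compatible with all Schubert varieties and all opposite Schubert
varieties. We use this only for the Schubert point and for the union of the
opposite Schubert divisors.

\begin{theorem}[{\cite{MR}, \cite[Theorem 2.3.1]{BK}}]\label{splitting}
Suppose that $k$ has characteristic $p$ and that $P$ is a Borel subgroup. For
each $y\in Y$ there are an ample effective divisor $H$, with $y\notin H$, and
a $p^{-1}$-linear splitting of $\cO_Y$ that maps each of the ideal sheaves of
$y$ and of $H$ into itself.
\end{theorem}

\section{Embedding into big Cohen-Macaulay algebras}

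In this section $k$ has characteristic $p>0$ and $p$ does not divide $d$. Our
aim is to show that the preimage of a curve carries only constant functions,
unless a projection $\pi_Q$ accounts for more. We begin with an abstract family
of curves $W$, subject to the following condition.

\medskip

\noindent $(*)$ \ $W$ is an integral scheme, finite and flat over $\PP^1_S$,
and $K$ is algebraically closed in the function field of $W$.

\begin{lemma}\label{lifting}
Let $W$ satisfy $(*)$ and let $\eta\in H^0(W,\cO_W/\n\cO_W)$. There exist an
integral scheme $W'$, a finite surjective morphism $W'\rar W$, and
$\beta\in H^0(W',\cO_{W'})$, such that $\eta$ and $\beta$ have the same image
in $H^0(W',\cO_{W'}/\n\cO_{W'})$.
\end{lemma}

\demo Let $a,b$ be homogeneous coordinates on $\PP^1_S$, let $t_1,\ldots,t_s$
be a regular system of parameters of $S$, and put
\[ R=\bigoplus_{j\geq 0}H^0(W,\cO_W(j)). \]
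This is a graded domain, module-finite over $S[a,b]$, with $\Proj R=W$. Since
$S$ is normal, $(*)$ gives $R_0=S$. For each $m>0$ the elements
$t_1,\ldots,t_s,a^m,b^m$ form a homogeneous system of parameters of $R$.

By Serre's vanishing theorem, for $m\gg 0$ we have
\[ H^1(W,\n\cO_W(m))=0, \qquad H^0(W,\n\cO_W(2m))=\n R_{2m}. \]
By the first equality, $a^m\eta$ and $b^m\eta$ lift to elements $u$ and $v$ of
$R_m$. By the second,
\[ b^mu-a^mv\in \n R. \]

We now embed $R$ into the algebra $\Rgr$ of Theorem~\ref{bigCM}. There $b^m$
is regular modulo $(\n,a^m)$, so that
\[ u=a^m\beta+\sum_i t_iu_i \]
with $\beta,u_i\in \Rgr$. Passing to homogeneous components, we may take
$\beta$ of degree $0$ and the $u_i$ of degree $m$. Substitution gives
$a^m(b^m\beta-v)\in\n\Rgr$. As $a^m$ is regular modulo $\n$, we also have
\[ v=b^m\beta+\sum_i t_iv_i \]
with $v_i\in\Rgr$ of degree $m$.

The elements $\beta,u_i,v_i$ generate over $R$ a graded domain $R'$ that is
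module-finite over $R$. Let $W'=\Proj R'$. It is covered by the open sets
$a\neq 0$ and $b\neq 0$, on which $\eta$ is represented by $u/a^m$ and by
$v/b^m$. Both fractions are congruent to $\beta$ modulo $\n$. \QED

\bigskip

The function $\beta$ is constant along the fibers of the family, but it is only
integral over $S$. A trace brings it back to $S$.

\begin{proposition}\label{trace}
Let $W$ satisfy $(*)$, and let $\Spec D\subset W$ be a closed subscheme such
that $D$ is a regular domain, free of rank $d$ over $S$. Then the restriction
map
\[ H^0(W,\cO_W/\n\cO_W)\lar D/\n D \]
has its image in $k$.
\end{proposition}

\demo Let $\eta$ be a section, and let $\delta\in D$ represent its
restriction. Take $W'$ and $\beta$ as in Lemma~\ref{lifting}. The ring
$S'=H^0(W',\cO_{W'})$ is a domain, module-finite over $S$. We regard it as a
subring of the integral closure $S^+$ of $S$ in an algebraic closure of $K$.

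We claim that the finite morphism
\[ h:W'\lar W_{S'}=W\times_S\Spec S' \]
is surjective. By $(*)$, the generic fiber of $W$ is geometrically irreducible.
Thus $W_{S'}$ is flat over the domain $S'$ with irreducible generic fiber, and
so it is irreducible. Since it is finite and surjective over $W$, its generic
point is the only point above the generic point of $W$. The closed set $h(W')$
maps onto $W$, so it contains that point, and the claim is proved.

\medskip

As $p$ does not divide $d$, the field of fractions of $D$ is separable over
$K$. Let $\sigma_1,\ldots,\sigma_d$ be the embeddings of $D$ into $S^+$ over
$S$. Each $\sigma_i$, together with the fixed inclusion $S'\subseteq S^+$,
defines a morphism $\Spec S^+\rar W_{S'}$. This morphism lifts to $W'$. Indeed,
the base change of $h$ is finite and surjective over $\Spec S^+$, and it has a
section because $S^+$ has no proper integral extension that is a domain.
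Pulling back the congruence between $\eta$ and $\beta$ along these lifts, we
obtain
\[ \sigma_i(\delta)\equiv\beta \pmod{\n S^+}, \qquad i=1,\ldots,d. \]
Their sum reads $\Tr(\delta)\equiv d\beta$, where $\Tr(\delta)\in S$. Therefore
\[ \sigma_1\bigl(\delta-d^{-1}\Tr(\delta)\bigr)\in \n S^+. \]
Theorem~\ref{summand}, applied to $\sigma_1$, gives
$\delta-d^{-1}\Tr(\delta)\in\n D$. \QED

\begin{remark}{\rm Lemma~\ref{lifting} also follows from Bhatt's geometric form
of the theorem of Hochster and Huneke (\cite[Theorem 1.5]{Bh}), by which a
finite cover of $W$ kills $\tau_{\geq 1}R\Gamma(W,\cO_W)$.
Proposition~\ref{trace} is a statement of cohomological flatness. Its relatives
are Raynaud's theorem over a discrete valuation ring (\cite{Ra}) and, in
characteristic zero, Koll\'ar's theorem on the top direct image of a dualizing
sheaf (\cite{Ko}).}
\end{remark}

It remains to verify $(*)$ for the family of translates. This is a
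connectedness assertion of a kind familiar for homogeneous spaces (compare
\cite{Fa}, \cite{De96}), and we prove the form that we need.

\begin{lemma}\label{connected}
Let $\gamma:C\rar Y$ be a nonconstant morphism from a smooth irreducible
projective curve, and let $Q=Q_{\gamma(C)}$. If all fibers of $\pi_Q\circ f$
are connected, then $K$ is algebraically closed in the function field of
$\cW_{\gamma}$.
\end{lemma}

\demo Let $K'$ be the algebraic closure of $K$ in that field, and let $G'$ be
the normalization of $G$ in $K'$. Since $\cW_{\gamma}$ is normal, its
projection to $G$ factors through $G'$. Let $\Delta\subseteq G$ be the closed
set of points over which $G'\rar G$ is not \'etale.

Take $c\in C$ and put $y=\gamma(c)$. The fiber of $\cW_{\gamma}$ over $c$ is
$\cW_y=G\times_YX$, formed with the orbit map $o_y:G\rar Y$, $g\mapsto gy$. It
is an integral scheme, finite and surjective over $G$, so it dominates $G'$.
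Hence
\[ K\subseteq K'\subseteq K\otimes_{k(Y)}k(X). \]
In particular $K'$ is separable over $K$, and $\Delta\neq G$.

The extension $k(Y)\subseteq K$ given by $o_y$ is regular, since $o_y$ is
locally trivial with fiber $P_y$. If $L$ is a Galois closure of $k(X)$ over
$k(Y)$, then $K\otimes_{k(Y)}L$ is a Galois extension of $K$ with the same
group. By Galois theory $K'=K\otimes_{k(Y)}L'$ for a field $L'$ between $k(Y)$
and $k(X)$. Let $X'$ be the normalization of $Y$ in $L'$. Then $f$ factors
through a surjection $X\rar X'$. As $o_y$ is smooth, $G\times_YX'$ is normal,
and therefore
\[ G'\simeq G\times_YX' \]
over $G$. It follows that $\Delta$ is the preimage under $o_y$ of the branch
locus of $X'\rar Y$. Thus $\Delta$ is stable under right multiplication by
$P_y$. This holds for every $c\in C$, so $\Delta Q=\Delta$.

\medskip

Now fix $c$, with the corresponding $y$ and $X'$, and choose $g\notin\Delta$.
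The coset $gQ$ misses $\Delta$, so $X'\rar Y$ is \'etale over the fiber
$\Phi=gQy$ of $\pi_Q$. The smooth projective variety $\Phi\simeq Q/P_y$ is
rational, and hence all of its finite \'etale covers are trivial
(\cite[Expos\'e XI, 1.2]{SGA1}). So the preimage of $\Phi$ in $X'$ has $[K':K]$
connected components. But it is the image of the connected set $f^{-1}(\Phi)$.
Therefore $K'=K$. \QED

\begin{theorem}\label{nosections}
Under the hypotheses of Lemma~\ref{connected},
\[ H^0(C,\gamma^*E^{\vee})=0. \]
\end{theorem}

\demo Let $W=\cW_{\gamma}\times_G\Spec S$, and choose a finite morphism
$C\rar\PP^1$. By Lemmas~\ref{family} and~\ref{connected}, $W$ satisfies $(*)$.
Its closed fiber is $C\times_YX$, so that
\[ H^0(W,\cO_W/\n\cO_W)=H^0(C,\gamma^*\cA)=k\oplus H^0(C,\gamma^*E^{\vee}). \]
For $c\in C$, the fiber of $W\rar C$ over $c$ is $\Spec D_{\gamma(c)}$. By
Proposition~\ref{trace}, the value at $c$ of any section of $\gamma^*\cA$ is a
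scalar multiple of $1$. A section of the summand $\gamma^*E^{\vee}$ therefore
vanishes at every point of $C$, and so it is zero. \QED

\section{Ampleness versus the connectedness of fibers}

To combine Theorem~\ref{nosections} with Lemma~\ref{fibers}, we must know that
$E$ is globally generated in positive characteristic. The proof given in
\cite{KM} is over $\mathbb{C}$. We use instead the method of Frobenius
splitting (\cite{MR}, \cite{BK}), again on the family of translates.

\begin{proposition}\label{spanned}
Suppose that $k$ has characteristic $p>0$. Then $E$ is globally generated,
whatever the degree of $f$.
\end{proposition}

\demo It suffices to prove that $\cA^{\vee}$ is globally generated. For then
some homomorphism $\cA\rar\cO_Y$ sends $1$ to a nonzero constant, and $E$ is a
direct summand of $\cA^{\vee}$.

Let $B\subseteq P$ be a Borel subgroup. The projection $G/B\rar Y$ is locally
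trivial with fiber $P/B$. So the base change of $f$ is a covering of $G/B$, and
a vector bundle on $Y$ has the same global sections as its pullback. We may
therefore assume that $P=B$.

Fix $y\in Y$, and let $H$ and the splitting $\varphi$ be as in
Theorem~\ref{splitting}. Put $Y_S=\Spec S\times Y$, and let $\cB$ be the
pullback of $\cA$ under the action map $Y_S\rar Y$. The restriction of $\cB$ to
the closed fiber of $Y_S$ is $\cA$, and its restriction to the section
$\Sigma=\Spec S\times\{y\}$ is $D=D_y$. Since $D$ is free over $S$, it is
enough to show that every $S$-linear map $\nu:D\rar S$ extends to a
homomorphism $\cB\rar\cO_{Y_S}$. Reduction modulo $\n$ will then show that
$\cA^{\vee}$ is generated at $y$.

\medskip

By Serre's vanishing theorem there is a power $q=p^e$ such that every
$S$-linear map $D\rar S$ extends to a homomorphism
\[ \cB\lar\cO_{Y_S}((q-1)H). \]
Here we identify the target with $\cO_{Y_S}$ near $\Sigma$, as we may since
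$y\notin H$.

If $h$ is a local equation of $H$ and $u$ is a regular function, then
\[ \varphi^e(h^{1-q}u)=h^{-1}\varphi^e(hu) \]
is regular. So $\varphi^e$ maps $\cO_Y((q-1)H)$ to $\cO_Y$. Since it preserves
the ideal of $y$, we also have $\varphi^e(u)(y)=u(y)^{1/q}$.

The local ring $S$ is regular and has finite Frobenius map. By duality there is
a $q^{-1}$-linear map $\tau:S\rar S$ such that every $q^{-1}$-linear map
$S\rar S$ has the form $s\mapsto\tau(ss_0)$ for a unique $s_0\in S$. The rule
$s\otimes u\mapsto\tau(s)\otimes\varphi^e(u)$ defines a $q^{-1}$-linear map
\[ \Psi:\cO_{Y_S}((q-1)H)\lar\cO_{Y_S}, \qquad\mbox{with}\quad
\Psi(w)|_{\Sigma}=\tau(w|_{\Sigma}). \]

\medskip

The regular ring $D$ has a $q^{-1}$-linear splitting $\theta$. For $w\in D$ the
map $s\mapsto\nu(\theta(sw))$ is $q^{-1}$-linear, so there is a unique
$\lambda_0(w)\in S$ with
\[ \nu(\theta(sw))=\tau(s\lambda_0(w)) \quad\mbox{for all } s\in S. \]
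By uniqueness $\lambda_0:D\rar S$ is $S$-linear. Extend it to a homomorphism
$\lambda:\cB\rar\cO_{Y_S}((q-1)H)$, and consider
\[ \cB\lar\cO_{Y_S}, \qquad w\mapsto\Psi(\lambda(w^q)). \]
This map is $\cO_{Y_S}$-linear. Its restriction to $\Sigma$ sends $w\in D$ to
$\tau(\lambda_0(w^q))=\nu(\theta(w^q))=\nu(w)$, as required. \QED

\bigskip

We can now prove the theorem announced in the Introduction.

\begin{theorem}\label{main}
Let $f:X\rar Y=G/P$ be a covering whose degree is not divisible by the
characteristic of $k$. Then $E$ is globally generated, and the largest
dimension of a fiber of $\PP(E)\rar\PP(H^0(Y,E))$ is $r(f)$. In particular,
$E$ is ample if and only if $X\rar G/Q$ has connected fibers for every
parabolic subgroup $Q\supsetneq P$.
\end{theorem}

\demo We first show that $E$ is globally generated and that
$\dim Z_v\leq r(f)$ for all $v\neq 0$.

Suppose that $k$ has characteristic $p>0$. Global generation is
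Proposition~\ref{spanned}. Let $Z$ be an irreducible component of positive
dimension of some $Z_v$, and let $Q=Q_Z$. By Lemma~\ref{stabilizers} there is
an irreducible curve in $Z$ whose stabilizers generate $Q$. Let
$\gamma:C\rar Y$ be its normalization. By Lemma~\ref{fibers},
$H^0(C,\gamma^*E^{\vee})\neq 0$. Theorem~\ref{nosections} then shows that
$\pi_Q\circ f$ has a disconnected fiber. Since $Z$ lies in a fiber of $\pi_Q$,
we get $\dim Z\leq r(f)$.

\medskip

Suppose that $k$ has characteristic zero. The group $G$ and the finitely many
parabolic subgroups containing $P$ have split models over $\mathbb{Z}$. Choose
a finitely generated subring $\Lambda\subset k$, containing $1/d$, over which
$f$ has a model $f_{\Lambda}:X_{\Lambda}\rar Y_{\Lambda}$. After inverting an
element of $\Lambda$, we may assume the following.
\begin{itemize}
\item[(i)] $X_{\Lambda}$ is smooth over $\Lambda$ with geometrically
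irreducible fibers, and $f_{\Lambda}$ is finite and flat of degree $d$.
\item[(ii)] The module $V_{\Lambda}=H^0(Y_{\Lambda},E_{\Lambda})$ is free, and
its formation commutes with base change.
\item[(iii)] Whenever $X\rar G/Q$ has connected fibers, the direct image of
$\cO_{X_{\Lambda}}$ on $(G/Q)_{\Lambda}$ is the structure sheaf.
\end{itemize}
For (iii), note that the corresponding statement holds over $k$, because $G/Q$
is normal and the characteristic is zero.

Let $\overline{f}$ be the covering obtained over an algebraic closure of the
residue field at a closed point of $\Spec\Lambda$. By (iii) and Zariski's
connectedness theorem, $r(\overline{f})\leq r(f)$. By (ii) and the case already
treated, the cokernel of $V_{\Lambda}\otimes\cO_{Y_{\Lambda}}\rar E_{\Lambda}$
vanishes at every closed point, so it is zero. We thus have a morphism
$\PP(E_{\Lambda})\rar\PP(V_{\Lambda})$. The points of the target over which the
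fiber has dimension greater than $r(f)$ form a closed set. By the case already
treated this set has no closed point, so it is empty. Base change to $k$ gives
our assertion.

\medskip

For the opposite inequality, in any characteristic, let $\Phi$ be a fiber of
some $\pi_Q$ such that $\dim\Phi=r(f)$ and $f^{-1}(\Phi)$ is disconnected. Then
$H^0(\Phi,\cA|_{\Phi})\neq k$, so $H^0(\Phi,E^{\vee}|_{\Phi})\neq 0$. By
Lemma~\ref{fibers}, $\Phi$ is contained in some $Z_v$. \QED

\begin{corollary}\label{debarre}
Let $Y=G/P$ have Picard number one. The Tschirnhausen bundle of a covering of
$Y$ is ample whenever the characteristic of $k$ does not divide the degree. In
particular, Debarre's conjecture is true.
\end{corollary}

\demo The only parabolic subgroup that properly contains $P$ is $G$, and $X$ is
connected. \QED

\bigskip

The next example shows that some restriction on the characteristic is
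necessary.

\begin{example}\label{wild}{\rm Let $k$ have characteristic $2$, and let
$Y\subset\PP^4$ be the smooth quadric $x_4^2=x_0x_1+x_2x_3$. The morphism
\[ f:\PP^3\lar Y, \qquad
(u_0:u_1:u_2:u_3)\mapsto(u_0^2:u_1^2:u_2^2:u_3^2:u_0u_1+u_2u_3), \]
is a covering of degree $4$. The preimage of the line
$\ell=\{x_0=x_2=x_4=0\}$ is defined by the ideal
\[ (u_0^2,\ u_2^2,\ u_0u_1+u_2u_3). \]
It is covered by the charts $u_3\neq 0$ and $u_1\neq 0$, on which the fractions
$u_0/u_3$ and $u_2/u_1$ glue to a global function $\eta$. Setting $u_3=1$, the
first chart has coordinate ring $k[u_0,u_1]/(u_0^2)$, and there $\eta=u_0$.
Thus $\eta$ is nilpotent and nonzero. It follows that
$H^0(\ell,E^{\vee}|_{\ell})\neq 0$, and $E$ is not ample.}
\end{example}

This covering is inseparable, which leaves one case undecided.

\begin{problem}{\rm Does Theorem~\ref{main} hold for separable coverings whose
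degree is divisible by the characteristic? For such coverings, the only step of
the proof that fails is the division by $d$ in Proposition~\ref{trace}.}
\end{problem}

\section{Coverings of small degree}

In this section $k=\mathbb{C}$, and cohomology has rational coefficients. The
passage from the positivity of $E$ to the topology of $X$ is due to Lazarsfeld
\cite{La80}. We include his argument, with the adjustment needed when
$r(f)>0$. It uses the hard Lefschetz theorem for vector bundles (\cite{BG},
\cite{So}; see \cite[Section 7.1]{La04}): if $F$ is ample of rank $m$ on a
smooth projective variety $X'$, then multiplication by $c_m(F)$ is injective on
$H^i(X')$ for $i\leq\dim X'-m$.

\begin{theorem}\label{barth}
Let $f:X\rar Y$ be a covering of degree $d$ of a complex rational homogeneous
space of dimension $n$. Then $f^*:H^i(Y)\rar H^i(X)$ is an isomorphism for
\[ i\leq n+1-d-r(f). \]
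\end{theorem}

\demo Put $m=d-1$, $r=r(f)$ and $c=c_m(E)$, and let $0\leq i\leq n-m-r$. Since
$f_*f^*$ is multiplication by $d$, it suffices to prove that $f_*$ is injective
on $H^i(X)$.

The surjection $\Sym(E^{\vee})\rar\cA$ defines a closed embedding $j$ of $X$
into the total space of $E$. It is homotopic to the composite of $f$ with the
zero section. Hence $j^*j_*\alpha=f^*(c\cdot f_*\alpha)$ for all
$\alpha\in H^*(X)$. Together with the self-intersection formula
$j^*j_*\alpha=(j^*j_*1)\cdot\alpha$, this gives
\[ d\,f^*c\cdot\alpha=f^*(c\cdot f_*\alpha). \]
So the kernel of $f_*$ is annihilated by $f^*c=c_m(f^*E)$.

\medskip

By Theorem~\ref{main}, the sets $f^{-1}(Z_v)$ have dimension at most $r$. They
are parametrized by a projective space of dimension $\dim V-1$. Fix a
projective embedding of $X$. Containing a given variety of positive dimension
imposes at least $l+1$ conditions on the hypersurfaces of degree $l$. Thus, if
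$r>0$, a general hypersurface of degree $l\geq\dim V$ meets every
$f^{-1}(Z_v)$ in dimension at most $r-1$. After $r$ such sections we reach a
smooth subvariety $X'\subseteq X$ of dimension $n-r$ that meets every
$f^{-1}(Z_v)$ in a finite set. The restriction of $f^*E$ to $X'$ is then ample.

If $\alpha\in H^i(X)$ and $f_*\alpha=0$, the hard Lefschetz theorem for this
bundle gives $\alpha|_{X'}=0$. The Lefschetz hyperplane theorem now gives
$\alpha=0$. \QED

\bigskip

In Picard number one we have $r(f)=0$, and the bound is the same as
Lazarsfeld's bound for projective space.

\begin{corollary}
Let $Y$ be a complex rational homogeneous space of dimension $n$ and Picard
number one, and let $X$ be a covering of $Y$ of degree $d$. Then
$H^i(Y)\simeq H^i(X)$ for $i\leq n+1-d$. In particular $b_1(X)=0$ if
$d\leq n$, and $X$ has Picard number one if $d\leq n-1$.
\end{corollary}

\begin{thebibliography}{99}

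\bibitem{Bh} B. Bhatt, Derived splinters in positive characteristic,
Compos. Math. {\bf 148} (2012), 1757--1786.

\bibitem{BG} S. Bloch and D. Gieseker, The positivity of the Chern classes of
an ample vector bundle, Invent. Math. {\bf 12} (1971), 112--117.

\bibitem{BK} M. Brion and S. Kumar, {\em Frobenius Splitting Methods in
Geometry and Representation Theory}, Birkh\"auser, Boston, 2005.

\bibitem{De96} O. Debarre, Th\'eor\`emes de connexit\'e pour les produits
d'espaces projectifs et les grassmanniennes, Amer. J. Math. {\bf 118} (1996),
1347--1367.

\bibitem{De06} O. Debarre, On coverings of simple abelian varieties,
Bull. Soc. Math. France {\bf 134} (2006), 253--260.

\bibitem{Fa} G. Faltings, Formale Geometrie und homogene R\"aume,
Invent. Math. {\bf 64} (1981), 123--165.

\bibitem{GHV} L. Ghezzi, J. Hong and W. V. Vasconcelos, The signature of the
Chern coefficients of local rings, Math. Res. Lett. {\bf 16} (2009), 279--289.

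\bibitem{Gi} D. Gieseker, $p$-ample bundles and their Chern classes,
Nagoya Math. J. {\bf 43} (1971), 91--116.

\bibitem{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental} (SGA 1), Lecture Notes in Math. {\bf 224}, Springer, Berlin, 1971.

\bibitem{Ho} M. Hochster, Contracted ideals from integral extensions of regular
rings, Nagoya Math. J. {\bf 51} (1973), 25--43.

\bibitem{HH} M. Hochster and C. Huneke, Infinite integral extensions and big
Cohen-Macaulay algebras, Ann. of Math. {\bf 135} (1992), 53--89.

\bibitem{Hu} J. E. Humphreys, {\em Linear Algebraic Groups}, Springer,
New York, 1975.

\bibitem{Kim} M. Kim, A Barth--Lefschetz type theorem for branched coverings of
Grassmannians, J. Reine Angew. Math. {\bf 470} (1996), 109--122.

\bibitem{KM} M. Kim and L. Manivel, On branched coverings of some homogeneous
spaces, Topology {\bf 38} (1999), 1141--1160.

\bibitem{Kl} S. L. Kleiman, The transversality of a general translate,
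Compositio Math. {\bf 28} (1974), 287--297.

\bibitem{Ko} J. Koll\'ar, Higher direct images of dualizing sheaves I,
Ann. of Math. {\bf 123} (1986), 11--42.

\bibitem{La80} R. Lazarsfeld, A Barth-type theorem for branched coverings of
projective space, Math. Ann. {\bf 249} (1980), 153--162.

\bibitem{La04} R. Lazarsfeld, {\em Positivity in Algebraic Geometry II},
Springer, Berlin, 2004.

\bibitem{Ma} L. Manivel, Vanishing theorems for ample vector bundles,
Invent. Math. {\bf 127} (1997), 401--416.

\bibitem{MR} V. B. Mehta and A. Ramanathan, Frobenius splitting and cohomology
vanishing for Schubert varieties, Ann. of Math. {\bf 122} (1985), 27--40.

\bibitem{PS} T. Peternell and A. J. Sommese, Ample vector bundles and branched
coverings, Comm. Algebra {\bf 28} (2000), 5573--5599.

\bibitem{Ra} M. Raynaud, Sp\'ecialisation du foncteur de Picard,
Publ. Math. IH\'ES {\bf 38} (1970), 27--76.

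\bibitem{So} A. J. Sommese, Submanifolds of Abelian varieties,
Math. Ann. {\bf 233} (1978), 229--256.

\end{thebibliography}

\end{document}
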